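\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\dm{d_{\rm min}}
\def\eps{\epsilon}
\def\step#1{\medskip\noindent{\bf #1}}

\begin{document}

\title{A Local Limit Theorem for Shortest Paths in Critical Planar Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine the asymptotic probability that two sites are at chemical distance
exactly $t$ in critical site percolation on the triangular lattice. The shortest
path scaling function exists as a pointwise limit, is continuous, and vanishes at
the origin with the exponent $g_1=25/24$ predicted by Ziff. For the growth from
two seeds we prove $\mu=\lambda-1=5/(4\dm)$. The main new tools are sharp
regularity estimates for the law of the chemical distance, valid down to single
lattice steps.
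\end{abstract}

\section{Introduction}

Most static exponents of two-dimensional percolation are now known rigorously.
Much less has been proved about shortest paths, which govern how an epidemic
spreads through a critical cluster.

Let $D(x,y)$ be the chemical distance, i.e. the number of steps in a shortest
open path from $x$ to $y$. An epidemic started at the origin reaches $x$ at time
$t$ with probability $\rho(x,t)=\P(D(0,x)=t)$. At the threshold one expects
\be
 \rho(x,t)\approx t^{-1-2\beta/\nu_t}\,\phi(|x|/t^{1/\dm}),\qquad
 \phi(\zeta)\propto\zeta^{g_1}\quad(\zeta\to0),            \label{ansatz}
\ee
where $\nu_t=\nu\dm$, and $\beta/\nu=5/48$ in the plane. Our aim is to prove both
parts of eq.(\ref{ansatz}).

Porto {\it et al.} \cite{porto} proposed $g_1=\dm-\beta/\nu$. Grassberger
\cite{grass} tested this by growing clusters from two near-by seeds (see also
\cite{dok}). Let $N(t)$ be the probability that both are alive at time $t$ and
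have not met. Writing $N(t)\approx t^{-\mu}$ and $\rho\approx t^{-\lambda}$, he
found numerically $\mu=\lambda-1=1.1055(10)$ and $g_1=1.041(1)$, in conflict with
that proposal. Ziff \cite{ziff} then identified $N(t)$ with the probability of
four arms of extent $t^{1/\dm}$, and predicted $g_1=25/24$.

This prediction takes eq.(\ref{ansatz}) for granted, and it differentiates an
asymptotic law with respect to $t$. The rigorous results are weaker. On the square
lattice, Damron, Hanson and Sosoe \cite{dhs} bounded the tail of $D(0,x)$ by a
small power, and used four-arm events to show that its second moment diverges.
On the triangular lattice, \mbox{Dankovi\'c}, Markering, Miller and Yuan
\cite[Theorem 1.1, Corollary 1.2]{dmmy} recently proved the following, which we
shall use.

\medskip\noindent
{\it There are constants $q_n=n^{\dm+o(1)}$, of the order of the shortest crossing
of the rhombus $[0,n)^2$, with this property. For each $m$, the cluster (open or
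closed) of the rhombus with the $m$-th largest diameter, with its chemical metric
divided by $q_n$ and its positions divided by $n$, converges in law to a compact
metric space with a continuous map to the plane, in the
Gromov--Hausdorff-function topology.}

\medskip
Convergence in law gives no information on a single value of $t$, nor on two
given sites. We supply both. Consider site percolation with $p=1/2$ on the
triangular lattice, and let $|x|$ be the maximum norm in oblique coordinates.
Throughout, $x$ is neither the origin nor one of its neighbours. Let $\pi_1(R)$
be the probability of an open path from $0$ to distance $R$, and put
\[
 L=L(t)=\min\{n:q_n\ge t\},\qquad \mu=5/(4\dm).
\]

\noindent{\bf Theorem.} {\it
(a) There is a continuous function $\phi$ on $\mathbb R^2\setminus\{0\}$ such that
\[
 t\,\rho(x,t)/\pi_1(L)^2\to\phi(\xi)
 \quad\mbox{whenever $t\to\infty$ and $x/L\to\xi\ne0$.}
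\]
(b) For each $\xi\neq0$, $\zeta^{-25/24}\phi(\zeta\xi)$ has a finite positive
limit as $\zeta\downarrow0$.

\noindent
(c) There are a function $a(x)=|x|^{25/24+o(1)}$ and a function $f$, regularly
varying with index $-1-\mu$, such that
\[
 \rho(x,t)=(1+o(1))\,a(x)f(t)\quad\mbox{uniformly as $|x|/L\to0$.}
\]
(d) For fixed $x$ and large $t$, $N(t)\asymp tf(t)$.}

\medskip
Here $\asymp$ denotes equality up to bounded factors. Since
$\pi_1(L)^2=t^{-2\beta/\nu_t+o(1)}$, parts (a) and (b) are a precise form of
eq.(\ref{ansatz}). Part (c) includes fixed $x$, so that $\lambda=\mu+1$.

The idea is to find pieces of the cluster which the shortest path must traverse,
and whose lengths can be resampled independently. Steps 2--4 show that such
pieces are abundant. We borrow here Kesten's fences \cite{kesten}, and the local
modification idea behind his pattern theorem \cite{pattern} and behind \cite{ag}.
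Step 5 constructs pieces whose length has a smooth law, and Steps 6 and 7 transfer
this smoothness to $\rho$. Steps 8--10 identify the limits.

We write $\Lambda_R(z)=z+[-R,R]^2$ and
$A(z;r,R)=\Lambda_R(z)\setminus\Lambda_r(z)$, omit $z=0$, and ignore rounding.
A cluster of a region is a component of one colour (open or closed) in that
region. It is a {\it crossing cluster} of an annulus if it meets both boundaries.
Let $\pi_1(r,R)$ and $\pi_4(r,R)$ be the probabilities of one open arm and of four
alternating arms across $A(r,R)$, both equal to 1 if $R\le r$.

We use freely the RSW, Harris and BK inequalities, arm separation and
quasi-multiplicativity \cite{kesten,nolin}. Three arms in a half-plane have
probability at most $C(r/R)^2$. Six arms in the plane, not all of one colour,
have probability at most $C(r/R)^{2.9}$, since their exponent is $35/12$
\cite{nolin,sw}. The probabilities $\pi_1(R)$ and $\pi_4(R)$ of arms from the
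lattice scale vary regularly with indices $-5/48$ and $-5/4$, and
$\pi_1(\eps R,R)$ converges as $R\to\infty$ \cite{sw,lsw,gps}.

A {\it source} $S$ of radius $r$ is either $\{0,x\}$ with $|x|=r$, or $\Lambda_r$.
Let $E_S(R)$ be the event that at least two open clusters of $\Lambda_R$ meet both
$S$ and $\partial\Lambda_R$, and $e_S(R)$ its probability. For $S=\{0,x\}$ and
$R\ge4r$ it implies an arm of extent $r/3$ at each seed and four arms across
$A(2r,R)$, and arm separation gives
\be
 e_S(R)\asymp w(R):=\pi_1(r)^2\pi_4(r,R).                 \label{w}
\ee
For $S=\Lambda_r$ we have $e_S(R)\asymp\pi_4(r,R)$. We also need a {\it one-cluster
version}, in which $E_S(R)$ asks for one such cluster and $S$ is $\{0\}$ or
$\Lambda_r$.

Let $\Omega$ be any of these intersections of arm events in disjoint annuli. By
quasi-multiplicativity, waiving its requirements in $i$ dyadic annuli increases
its probability by at most a factor $C^i$. Call a rhombus $Q$ {\it admissible} if
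its side is at most its distance from $S$, or, when $S=\Lambda_r$, at most $r$.
For any function $F\ge0$ of the sites in such a $Q$ we get
\be
 \E[F;\Omega]\le C\,\E[F]\,\P(\Omega).                    \label{del}
\ee

\step{Step 1. Moments.}
The number of clusters of diameter at least $\eps n$ in $[0,n)^2$ has exponential
tails. We may thus sum the quoted theorem over $m$. By colour symmetry, the
intensity measure of the rescaled open clusters converges weakly, away from
diameter zero. A cluster which avoids the boundary of $[0,n)^2$ is also a cluster
of $[0,bn)^2$ for $b>1$. The chemical diameters of macroscopic such clusters thus
have limit laws on $(0,\infty)$ under both normalizations, and $q_{bn}/q_n$ must
converge. By Karamata's characterization theorem, $q_n$ varies regularly with
index $\dm\in[1,2]$. In particular,
\be
 q_{L(t)}\sim t,\qquad c(R/r)^{1/2}\le q_R/q_r\le C(R/r)^3\quad(r\le R). \label{q}
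\ee
The intensity measures converge locally on the infinite lattice too, because a
cluster meeting $\Lambda_n$ is unlikely to leave $\Lambda_{bn}$ for large $b$.

For a rhombus $Q$ of side $n$, let $X(Q)$ be the sum of ($1+$ chemical diameter)
over the open clusters of $Q$ with diameter at least $n/10$. The quoted theorem
shows that $X(Q)/q_n$ is tight. As the limiting maps to the plane are continuous,
it also shows that, uniformly in $n$,
\be
 \P(Q\mbox{ has an open path of diameter}\ge n/10\mbox{ and length}\le\delta q_n)
 \to0                                                     \label{short}
\ee
as $\delta\to0$. We claim that $\|X(Q)\|_p\le C_pq_n$ for every $p$.

Cover $Q$ by $O(M^2)$ rhombi $Q'\subset Q$ of side $n'=n/M$ with bounded overlap,
so that each set $Q\cap\Lambda_{n'/5}(z)$ lies in one of them. The number of sites
which a shortest path has in a connected subgraph is at most one plus the
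chemical diameter of that subgraph. Hence $X(Q)\le\sum X(Q')$. Splitting the sum
into boundedly many independent families, Rosenthal's inequality gives
\[
 \|X(Q)\|_p\le C_p\big(M^2\,\E X(Q')+M^{2/p}\|X(Q')\|_p\big).
\]
By tightness, $\E X(Q')\le C(\eps)q_{n'}+\eps\|X(Q')\|_p$ for each $\eps>0$. Take
$p>4$, then $M$ large, then $\eps$ small. By eq.(\ref{q}), the ratios
$b_n=\|X(Q)\|_p/q_n$ satisfy $b_n\le C+b_{n'}/2$, which proves the claim.

Let $Y_S(R)$ be the largest chemical diameter of an open cluster of $\Lambda_R$
meeting $S$. For $S=\Lambda_r$ we disregard, here and in Step 9, clusters of
diameter less than $r$. The same covering argument, with a Whitney cover of
$\Lambda_R$ by admissible rhombi, boundedly many of each dyadic size, gives
\be
 Y_S(R)\le C+\sum_QX(Q),\qquad
 \E[Y_S(R)^p;\Omega]\le C_p\,q_R^p\,\P(\Omega).           \label{Y}
\ee
The second bound follows from the first by eqs.(\ref{del}) and (\ref{q}).

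\step{Step 2. Fences.}
We need to prolong all crossing clusters of $A(u,2u)$ into its hole at once.
Only the case of four or more crossing clusters will occur. Their colours
alternate, and their contacts with the inner boundary lie in consecutive arcs.
Let $z_i$ be the first contact, counterclockwise, of the $i$-th cluster. For
$\delta\ll\eta^2\ll1$ and large $u$, the following hold with probability close to 1.

(1) No crossing cluster comes within $\eta^{1/3}u$ of an inner corner. This is the
one-arm bound.

(2) The $z_i$ are at least $10\eta u$ apart. Otherwise three consecutive clusters
give three half-plane arms, and a union bound yields
$C\eta^{-1}(\eta^{2/3})^2$.

(3) Each $z_i$ is joined in $\Lambda_{\eta u}(z_i)$, by a path of its colour, to
the line at depth $\delta u$ in the hole. Otherwise a path of the other colour
separates its cluster from this line. There are again three half-plane arms, and a
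union bound yields $C\delta^{-1}(\delta/\eta)^2$.

Call a configuration of the annulus {\it fenced} if (1)--(3) have conditional
probability at least $1/2$, or if it has fewer than four crossing clusters. For
any tolerance $\eps$ we can choose $\eta,\delta$ so that it is fenced with
probability at least $1-\eps$.

Given a fenced configuration, confine the end of each path in (3) to a box of
side $\delta u/10$ by the pigeonhole principle. Surround this box by a circuit of
the same colour and attach a corridor. The two colours use disjoint regions, so
RSW and Harris apply. Any planar pattern of disjoint monochromatic trees attached
to the crossing clusters can thus be realized in $A(u/2,u)$ with conditional
probability at least $c(\eps)$, there being finitely many patterns. Four
alternating branches can be made to end at fixed positions. They can then be
continued through $j$ more dyadic annuli at a cost $C_0^{-j}$, where $C_0$ does
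{\it not} depend on $\eps$. All this works outwards as well, and for bounded $u$
the outward paths can be drawn by hand. Unless stated otherwise, the tolerance is
$\eps_0=1/(8C_0)$.

\step{Step 3. Links are abundant.}
For $s$ a power of 2, the {\it tiles} are the translates of $[0,s)^2$ by
$s\mathbb Z^2$. A configuration of a tile is a {\it link} with circuit $\Gamma$ if
\begin{itemize}
\item $\Gamma$ lies in the concentric rhombus of side $s/2$ and has exactly two
open sites $v,v'$;
\item the two remaining arcs of $\Gamma$ lie in different closed clusters of the
tile, both reaching its boundary.
\end{itemize}
By duality an open path across the tile separates these clusters, and it runs
inside $\Gamma$ from $v$ to $v'$. Let $Z$ be the length of the shortest such inner
connection. No open path in the tile joins $v$ to $v'$ outside $\Gamma$, since it
would cut off an arc from the boundary. Hence $Z\le X({\rm tile})$. A
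self-avoiding open path with ends outside the tile which enters the interior of
$\Gamma$ does so exactly once, between $v$ and $v'$. We say that it {\it traverses}
the link.

A {\it family} is a collection of disjoint classes of links, of total probability
at least $\alpha>0$, such that the members of a class share $\Gamma$ and agree on
and outside it. We use the same family in all tiles, and from now on consider
only its links. Given the classes and all sites outside the interiors of the
circuits, these interiors are independent. Resampling them changes no connection
between the other sites.

Two closed clusters of an annulus are {\it bridged} if they contain the two arcs
of a link whose tile lies in the annulus. An annulus is {\it bad} if it has three
or more closed crossing clusters, or two which are not bridged. We claim that,
for $M$ above an absolute constant,
\be
 \P(A(z;u,Mu)\mbox{ is bad})\le M^{-2.8}
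 \quad\mbox{if }u\ge K(\alpha,M)\,s .                     \label{bad}
\ee

Say that two closed clusters {\it touch} at an open site adjacent to both. If two
different closed crossing clusters of an annulus do not touch in it, Menger's
theorem gives two disjoint open crossings on either side of them, hence six arms.
Let $\cal N$ be the event that $A=A(z;u,Mu)$ has exactly two closed crossing
clusters and they are not bridged. Outside an event of probability $CM^{-2.9}$,
a bad $A$ satisfies $\cal N$, and the two clusters touch at some
$y\in A(z;2u,Mu/2)$.

Let $\Theta$ count the tiles at distance at least $u/2$ from $\partial A$ which
contain a touching site. Fix $n$ and radii $u/4=u_0\gg u_1\gg\dots\gg u_n$,
proportional to $u$. If $A(y;u_{i+1},u_i/2)$ has no touching site, it has six arms.
The probability that this occurs for some $y$ is at most
$C(Mu/u_{i+1})^2(u_{i+1}/u_i)^{2.9}$, which we can make as small as we wish. So
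one touching site implies $\Theta\ge n$, up to an event whose probability vanishes
as $u/s\to\infty$. Since $n$ is arbitrary, eq.(\ref{bad}) will follow from
\be
 \E[\Theta;{\cal N}]\le C(\alpha,M).                      \label{count}
\ee

Surround a tile $B$ by concentric dyadic annuli $A_0,\dots,A_J$, with radii from
a large multiple of $s$ up to about $u/4$. Let $G_j(B)$ be the event that $A_j$
is fenced, and that some filling of its hole produces $\cal N$ with a touching
site in $B$. This event does not depend on the hole. Looking for the innermost
fenced annulus, we get
\[
 \P({\cal N},\,B\mbox{ has a touching site})
 \le\sum_{j\le J}\eps_0^j\,\P(G_j(B))+\eps_0^{J+1}.
\]

On $G_j(B)$ fix such a filling, and let $\Lambda$ be $A_j$ together with its hole.
Connectivity in $\Lambda$ defines a non-crossing partition of the crossing
clusters of $A_j$. The touching site singles out one open block and two different
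closed blocks adjacent to it. Now refill the hole as follows. Put in $B$ a link
whose outer dyadic annulus is fenced outwards with tolerance $\alpha/2$; this has
probability at least $\alpha/2$. Join the members of each block by a tree. Let the
tree of the special open block pass through the link, and attach the trees of the
two special closed blocks to its two arcs. By Step 2 all this has conditional
probability at least $c(\alpha)C_0^{-j}$.

Every block is connected again. Two different closed blocks remain disconnected,
because an open path across $\Lambda$ separated them and this connection has been
rebuilt. The closed connections between sites outside $\Lambda$ are therefore
those of the chosen filling. So $A$ has exactly two closed crossing clusters,
bridged by $B$ but by no tile disjoint from $\Lambda$. In any one configuration
this can hold for at most $C4^j$ tiles $B$. Hence
$\sum_B\P(G_j(B))\le C(\alpha)(4C_0)^j$, and
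\[
 \E[\Theta;{\cal N}]\le C(\alpha)\sum_j(4C_0\eps_0)^j+C(Mu/s)^2\eps_0^{J+1}.
\]
This proves eq.(\ref{count}), and with it eq.(\ref{bad}).

We record how links become unavoidable. Suppose that $y$ is a {\it cut site},
lying on all open paths between two given sites. Suppose also that an annulus
which is not bad separates $y$ from both of them. Each self-avoiding path between
them crosses the annulus before and after $y$, in two different open clusters.
These two crossings separate the two closed crossing clusters, so one of them
traverses the bridging link. We call a link {\it forced} if all the paths traverse
it. The distance between the two sites is the sum of the lengths $Z$ of the forced
links and of a term which does not depend on their interiors.

\step{Step 4. Sealing an annulus.}
Cut sites are too often missing for a pointwise bound, so we need a substitute.
Call $A(u,2u)$ {\it sealed} if every open crossing of it enters the interior of
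some link in it. We claim that for each $\eps$ there is $\kappa(\alpha,\eps)>0$
such that
\be
 \P(A(u,2u)\mbox{ is not sealed})\le\eps\quad\mbox{if }s\le\kappa u. \label{seal}
\ee

By Menger's theorem, RSW and BK, there is $k$ such that with probability at least
$1-\eps/2$ some circuit around $A(4u/3,5u/3)$ has at most $k$ open sites. Choose
radii $u/10=u_0\gg u_1\gg\dots\gg u_{k^2}$, and consider the annuli
$A(z;3u_{i+1},u_i/4)$ with $z$ on a grid of mesh $u_{i+1}$ in $\Lambda_{2u}$.
By eq.(\ref{bad}), for small $s/u$, one of them is bad with probability at most
$C\sum_i(u/u_{i+1})^2(u_{i+1}/u_i)^{2.8}\le\eps/2$.

Some interval $(u_{i+1},u_i]$ contains no distance between two open sites of the
circuit. These sites then lie in the holes of disjoint annuli of our collection.
Each excursion of the circuit into a hole begins and ends with a closed crossing
of the annulus. These crossings lie in one cluster or in two bridged clusters. We
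can therefore replace the excursion by a curve which follows closed paths and
passes through the interior of at most one link. The new curve still winds around
the origin. An open crossing must meet it, and can do so only inside a link. This
proves eq.(\ref{seal}).

\step{Step 5. Links with a smooth length distribution.}
Let $g$ denote the mass function of $Z$ given its class, and $\hat g$ its
characteristic function. We construct, for all $s\ge s_1$ and with constants
(including $\alpha$) independent of $s$, three families whose classes satisfy
respectively
\begin{align}
 &|\hat g(\theta)|\le1-c\quad\mbox{for }1/16\le K_1q_s|\theta|\le1, \label{G1}\\
 &\|g(\cdot+h)-g\|_1\le C(|h|/q_s)^c\quad\mbox{for all integers }h, \label{G2}\\
 &\|g\|_\infty\le C/q_s.                                            \label{G3}
\end{align}

{\it First family.} Divide the tile into cells of side $\ell$, a small fixed
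dyadic fraction of $s$, with the cell $(0,0)$ at the centre. For $m\ge4$ assign
colours as follows. The boundary cells of $[-2,2]\times[-1,m+1]$ (the ring) are
closed, and so is the whole column $0$ except $(0,m)$. The whole row $0$ is open,
and so is the arch formed by $\{\pm1\}\times[0,m]$ and $(0,m)$. The cells
$(\pm2,0)$ and $(0,0)$, which received both colours, are treated separately.
Require that each other coloured cell be crossed both ways, and each domino of
two such cells of equal colour lengthwise, by paths of that colour.

Each of the three special cells is the middle of a horizontal and of a vertical
rectangle of three cells. At $(\pm2,0)$ require a {\it gate}. This is an open
crossing of the horizontal rectangle, together with a crossing of the vertical
one which is closed except for one site in the central quarter of the cell. A
gate has probability at least $c$, by the usual second moment estimate for sites
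with four separated arms. The ring now contains a circuit $\Gamma$ with two open
sites, which we select by a fixed rule.

Take two configurations $\omega,\omega'$ which are independent in the cell $(0,0)$
and equal elsewhere. There we require an open horizontal crossing in $\omega$ and
a closed vertical one in $\omega'$. Both configurations are then links with circuit
$\Gamma$, with lengths $Z$ and $Z'$. Conditioning on the special cells and using
Harris' inequality, we see that the whole picture $\cal P$ has probability at least
$e^{-Cm}$, if $s\asymp m\ell$. Moreover $\P({\cal P})$ is at least a constant times
the probability of those requirements which avoid the central block $Q$ of
$7\times7$ cells.

On $\cal P$ we have $Z\le X(Q)$. Hence $Z\le K_0q_\ell$ with conditional
probability at least $0.9$, where $K_0$ does not depend on $m$. In $\omega'$ the
inner path must go around the closed column, so it crosses each of the rows
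$1,\dots,m-2$ within the five middle columns. By eq.(\ref{short}) and independence,
half of these rows have a crossing shorter than $\delta q_\ell$ with probability at
most $2^m\eps(\delta)^{(m-2)/2}$, where $\eps(\delta)\to0$. This is below
$0.1\,\P({\cal P})$ for a $\delta$ independent of $m$. Now fix $m$ with
$\delta(m-2)/2\ge K_0+1$. By tightness of $X({\rm tile})/q_s$ there is $K_1$ such
that, with probability at least $c$, $\cal P$ holds and
\[
 Z+q_\ell\le Z'\le K_1q_s .
\]
Keep those configurations outside the central cell for which this event has
conditional probability at least $c/2$. For each, let the class consist of all
completions which are links with circuit $\Gamma$ and length at most $K_1q_s$.
For two independent members of a class,
$1-|\hat g(\theta)|^2=\E[1-\cos\theta(Z'-Z)]$, which gives eq.(\ref{G1}).

For the highest frequencies we need one more class, in a tile of fixed size.
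Take the lattice neighbours of $0$ to be $\pm(1,0),\pm(0,1),\pm(1,-1)$. Open the
horizontal axis and the sites $(-1,1),(0,1)$, close all others, and let the origin
take either colour. The two lengths differ by 1, so
$|\hat g(\theta)|=|\cos(\theta/2)|$.

{\it Second and third families.} Use the same picture with $m=4$ for a single
configuration, but make $(0,m)$ closed and require a gate also in the central cell
$I$. Let $F$ be the event that the requirements outside $I$ hold, that the tile is
a link with circuit $\Gamma$, and that the central quarter $I'$ of $I$ contains a
cut site between $v$ and $v'$. Then $\P(F)\ge c$. Put
\[
 \tilde g(t)=\P(F,\,Z=t\mid\mbox{sites outside }I).
\]

Consider links of the first family in smaller tiles, of side $s'\ll\ell$, within
$I$. Fix a large $M$, and let $u=K(\alpha,M)s'$ and
$n=\lfloor\log_M(\ell/8u)\rfloor$. Around each point $z$ of a grid of mesh $u$ in
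$I'$ take the $n$ disjoint annuli $A(z;M^iu,M^{i+1}u)$. By eq.(\ref{bad}), the
probability that more than $0.9n$ of them are bad for some $z$ is at most
$CM^{2n}2^nM^{-2.52n}\le Ce^{-cn}$. Apart from this event, $F$ implies that at
least $n/10$ small links are forced between $v$ and $v'$.

Condition on the classes and on everything outside the interiors of the small
links. This determines which links are forced. It also determines $F$: each
small tile lies in $I'$ or avoids it, and if a small link has a cut site in its
interior, then the two open sites of its circuit are cut sites too. Condition
also on the interiors of all but $n/10$ forced links. Then $Z$ is a constant plus
a sum of $n/10$ independent terms, each bounded by $K_1q_{s'}$ and obeying
eq.(\ref{G1}) at scale $s'$. Call this conditional law $\gamma$.

Let $\chi$ be smooth, equal to 1 on $[-1/2,1/2]$ and to 0 outside $[-1,1]$. Let
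$\chi_{s'}$ be the kernel on $\mathbb Z$ with Fourier transform
$\chi(K_1q_{s'}\theta)$, and $\psi_{s'}=\chi_{s'}-\chi_{2s'}$. The transform of
$\psi_{s'}$ is supported in the band of eq.(\ref{G1}). Hence
$\|\gamma*\psi_{s'}\|_\infty\le Ce^{-cn}/q_{s'}$. For $T\ge Cn$, the $\ell^1$ mass
of $\gamma*\psi_{s'}$ outside an interval of length $Tq_{s'}$ is at most $C/T$.
Optimizing in $T$ gives $\|\gamma*\psi_{s'}\|_1\le Ce^{-cn}$ with a new $c$, so
\[
 \E\|\tilde g*\psi_{s'}\|_1\le C(s'/s)^c .
\]
This bound is trivial for $s'\asymp s$. It holds also for the kernel
$\delta_0-\chi_{s_1}$, by the same argument with the link of fixed size. Summing,
we get $\E\|\tilde g-\tilde g*\chi_{s'}\|_1\le C(s'/s)^c$. By Markov's inequality
and a union bound over $s'$, a set of configurations outside $I$ with probability
at least $c$ satisfies
\[
 \|\tilde g\|_1\ge c,\qquad
 \|\tilde g-\tilde g*\chi_{s'}\|_1\le C(s'/s)^{c/2}\quad(s_1\le s'\le s).
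\]
For each of them, take as a class all completions in $F$. A shift by $h$ changes
$\chi_{s'}$ by at most $C|h|/q_{s'}$ in $\ell^1$. Choosing
$q_{s'}\asymp(|h|q_s)^{1/2}$ gives eq.(\ref{G2}).

Next fix $s'/s$ so that $\|\tilde g-\tilde g*\chi_{s'}\|_1\le\|\tilde g\|_1/4$.
We have $\|\tilde g*\chi_{s'}\|_\infty\le C/q_s$, so the values at which
$\tilde g>2C/q_s$ carry at most half of its mass. Deleting the corresponding
configurations from each class gives eq.(\ref{G3}).

\step{Step 6. The pointwise upper bound.}
Let $S=\{0,x\}$, $D=D(0,x)$ and $R_k=2^{k+2}|x|$. Let $J_k$ be the event that
$k\ge0$ is the first index for which the seeds are connected in $\Lambda_{R_k}$.
Write $R=R_k$ and $\rho_k(t)=\P(J_k,D=t)$. The event $J_k$ implies an arm event
$\Omega$ of probability at most $Cw(R)$. We claim that
\be
 \E[F;J_k,D=t]\le C\,\E[F]\,w(R)/q_R                      \label{anti}
\ee
for each function $F\ge0$ of the sites in an admissible rhombus $Q$.

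List the dyadic annuli $A(u,2u)\subset\Lambda_{R/8}$ from the outside inwards as
$A_0,A_1,\dots$. Omit the boundedly many which meet $Q$ or
$\Lambda_{|x|/2}(x)$. In each use the family of eq.(\ref{G3}) with
$s\asymp\kappa u$, so that eq.(\ref{seal}) holds with a small $\eps$, and end the
list when $s$ reaches $s_1$. Let $\tau$ be the index of the first sealed annulus,
or the length of the list if none is sealed. If $G\ge0$ does not depend on
$A_0,\dots,A_i$, then
\be
 \E[G;J_k,D=t,\tau=i]\le C(\eps)\,(8\eps)^i\,\E[G]/q_R .   \label{core}
\ee

Indeed, on $J_k$ a shortest path crosses $A_i$. If $A_i$ is sealed, the path
traverses a link in one of its $C\kappa^{-2}$ tiles. Fix this tile, its class, and
all sites outside it. Let $W$ be the least total length of two open paths which
join the seeds to $v$ and $v'$, in either order, and avoid the interior of
$\Gamma$. A shortest path of length $t$ can traverse the link only if $Z=t-W$.
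By eqs.(\ref{G3}) and (\ref{q}) this has conditional probability at most
$C(\eps)8^i/q_R$. The unsealed annuli $A_0,\dots,A_{i-1}$ supply the factor
$\eps^i$. If no annulus is sealed, eq.(\ref{core}) holds because then
$q_R\le C(\eps)8^i$.

Take for $G$ the product of $F$ and the indicator of $\Omega$, with the
requirements of $\Omega$ waived in $A_0,\dots,A_i$ and in the dyadic annuli
meeting $Q$. Then $\E[G]\le C^{i+1}\E[F]w(R)$, with $C$ independent of $\eps$.
For small $\eps$ the sum over $i$ converges, which proves eq.(\ref{anti}).

On $J_k$ we have $D\le Y_S(R)$. By eq.(\ref{Y}), a large value $D=t$ requires
$X(Q)\ge ct(n/R)^{1/4}$ for some Whitney rhombus $Q$, where $n$ is its side. This
event has probability at most $C_p(q_R/t)^p(n/R)^{p/4}$. Using its indicator in
eq.(\ref{anti}) and summing over $Q$, we obtain
\be
 \rho_k(t)\le C_p\,{w(R)\over q_R}\,\min\{1,(q_R/t)^p\}.   \label{rhok}
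\ee

\step{Step 7. Equicontinuity.}
We show that for each $\eta>0$ there is $\delta>0$ such that, for large $R$,
\be
 |\rho_k(t)-\rho_k(t')|\le\eta\,w(R)/q_R
 \quad\mbox{if }|t-t'|\le\delta q_R .                     \label{equik}
\ee
Take large $M$ and $n$. Choose an annulus $H=A(u,Mu)\subset\Lambda_{2^{-n}R}$,
with $u\ge c(M,n)R$, which lies either inside $\Lambda_{|x|/3}$ or outside
$\Lambda_{2|x|}$. In the first case let $F$ be the event that $H$ has two disjoint
open crossings. In the second let it be the event of six arms, not all of one
colour.

On $J_k\setminus F$ there is a cut site between the seeds in $H$. In the first
case this is Menger's theorem. In the second, the clusters of the seeds in
$\Lambda_{R/2}$ are distinct and both cross $H$, so there are two closed arms and
at most three disjoint open ones. Menger's theorem then applies to one of the two
clusters.

In both cases $\P(F)$ is at most $CM^{-0.1}$ times the probability of the arms
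which $\Omega$ requires in $H$. We can include $F$ in $G$ in eq.(\ref{core}) as
long as $i<n-C$, and we drop it for larger $i$. This gives
\[
 \P(F,J_k,D=t)\le C(M^{-0.1}+2^{-n})\,w(R)/q_R .
\]
Fix $M,n$ so that the prefactor is below $\eta/3$.

Now use the family of eq.(\ref{G2}). Cover $H$ by the holes of
$C(M)M_1^2$ annuli with radii $u/(10M_1)$ and $u/10$, centred in $H$. Take $M_1$
large, and then $s$ a small fixed multiple of $R$. By eqs.(\ref{bad}) and
(\ref{anti}), the event that one of these annuli is bad contributes at most
$(\eta/3)w(R)/q_R$ to $\rho_k(t)$. On the rest of $J_k$ there is a forced link in
one of a bounded number of admissible tiles $B$.

The event $J_k$ and the first forced link, in a fixed ordering of these tiles,
are unchanged by resampling interiors. Given everything except the interior of
that link, $D$ is $Z$ plus a constant. Put
$F_B=(1-g(Z+t'-t)/g(Z))_+$ if $B$ holds a link, and $F_B=0$ otherwise. Then
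\[
 \rho_k(t)-\rho_k(t')\le{2\eta\over3}\,{w(R)\over q_R}+\sum_B\E[F_B;J_k,D=t].
\]
By eq.(\ref{G2}), $\E[F_B]\to0$ as $\delta\to0$. So eq.(\ref{anti}), and the
symmetry between $t$ and $t'$, prove eq.(\ref{equik}).

We now sum over $k$. By eq.(\ref{rhok}), the terms decay geometrically as $R_k$
moves away from $L$. Hence, for $|x|/L$ bounded and $t$ large,
\be
 \rho(x,t)\le C{w(L)\over t},\qquad
 |\rho(x,t)-\rho(x,t')|\le\eta{w(L)\over t}\quad
 \mbox{if }|t-t'|\le\delta(\eta)t .                       \label{equi}
\ee
It remains only to find the limits of sums of $\rho$ over $t$.

\step{Step 8. Loss of memory.}
This step adapts Kesten's construction of the incipient infinite cluster
\cite{iic,bs}; related couplings are in \cite{gps}. Let $\sigma=1$ in the
one-cluster version and $\sigma=2$ otherwise. We claim that for each $\eta$ there
is $K$ such that the following holds for all $r$ and all sources
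$S,S'\subset\Lambda_r$. There are an annulus $H$ of outer radius $Kr$, an event
$\cal G$ depending on $A(4r,Kr)$, and a number $c_{S,S'}$ such that
\begin{itemize}
\item on $\cal G$, $H$ has exactly $\sigma$ open crossing clusters;
\item $\P(\Omega\setminus{\cal G})\le\eta\P(\Omega)$ whenever $\Omega$ requires
one arm ($\sigma=1$) or four arms ($\sigma=2$) across $A(4r,Kr)$;
\item for every configuration $h$ of $H$,
\be
 \P(E_S(Kr),{\cal G}\mid h)=(1+O(\eta))\,c_{S,S'}\,
 \P(E_{S'}(Kr),{\cal G}\mid h).                           \label{mix}
\ee
\end{itemize}

Take concentric annuli $H_1,\dots,H_n=H$, each with ratio of radii $M$, separated
by wide gaps. Call a configuration of $H_i$ good if it has exactly $\sigma$ open
crossing clusters. For $\sigma=2$ require also that its first and last dyadic
annuli be fenced towards the gaps, with tolerance $\eps'$. Let $\cal G$ be the
event that all are good. An extra crossing cluster costs four arms in place of
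one, or six in place of four. For given $n$, the second property thus holds if $M$
is large and then $\eps'$ small.

For good $h,h'$ on $H_i,H_{i+1}$, let ${\cal K}_i(h,h')$ be the conditional
probability that the union of these annuli and their gap has $\sigma$ open
crossing clusters. On $\cal G$, the event $E_S(Kr)$ is the intersection of these
events and of $E_S$ up to the outer radius of $H_1$. This is because an open path
can pass an $H_i$ only within one of its $\sigma$ crossing clusters. The left side
of eq.(\ref{mix}) is thus obtained from an initial vector, which alone depends on
$S$, by applying the matrices ${\cal K}_i$ and positive diagonal matrices.

Let $U(h)$ be the probability that the clusters of $h$ reach the middle of the gap
without merging, and define $V(h')$ likewise. Then ${\cal K}_i\le UV$. We claim
that ${\cal K}_i\ge cUV$ with an absolute constant. For $\sigma=1$ this follows
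from RSW and Harris.

For $\sigma=2$, let the gap consist of $J$ dyadic annuli on each side and a few
spare ones in the middle, at which the events defining $U$ and $V$ stop. Let $U_j$
be the probability that the two clusters get through $j$ annuli without merging
and that the $j$-th is fenced. Define $V_j$ likewise. Joining four alternating
arms by Step 2 gives
\[
 {\cal K}_i\ge c\,C_0^{-(J-j)-(J-j')}\,U_jV_{j'} .
\]
The fences of $h$ and $h'$ extend this to $j=0$ or $j'=0$, if we define $U_0=V_0$
as a suitable constant $c(\eps')>0$. Choose $J$ with $2^JU_0\ge1$. Looking for the
last fenced annulus, we get
\[
 U\le\eps_0^J+\sum_{j=1}^J\eps_0^{J-j}U_j\le\sum_{j=0}^J(2\eps_0)^{J-j}U_j ,
\]
and the same for $V$. As $2\eps_0C_0<1$, we conclude $UV\le C{\cal K}_i$.

The matrices ${\cal K}_i$ are thus positive, with cross-ratios bounded by an
absolute constant. By Birkhoff's theorem \cite{birk}, they have images of bounded
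diameter in Hilbert's projective metric and contract it by a fixed factor. Taking
$n$ large proves eq.(\ref{mix}). In particular,
\be
 e_S(R)=(1+O(\eta))\,c_{S,S'}\,e_{S'}(R)\quad\mbox{for all }R\ge Kr. \label{ratio}
\ee

\step{Step 9. Proof of (c) and (d).}
Let $D_S$ be the largest finite chemical distance between two sites of $S$ (zero
if there is none), and $T_S(t)=\P(D_S>t)$. If $E_S(R)$ fails, then
$D_S\le Y_S(R)$. Decompose according to the first dyadic $R\ge4r$ at which it
fails, and use eq.(\ref{Y}). For $4r\le\delta L\le L$ this gives
\be
 T_S(t)\le Ce_S(L),\qquad
 \P(D_S>t,\,E_S(\delta L)^c)\le C\delta\,e_S(L).           \label{tail}
\ee
Given $E_S(R)$, two of the clusters are joined further out with probability at
least $c$, by arm separation. By eq.(\ref{short}) and quasi-multiplicativity, a
crossing of $A(R/2,R)$ shorter than $\delta q_R$ has conditional probability below
$c/2$ for small $\delta$. Hence $T_S(t)\asymp e_S(L)$ for large $L/r$.

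For fixed $x$, survival of the two-seed process until time $t$ outside $E_S(R)$
implies $Y_S(R)\ge t$. The same decomposition therefore gives
\be
 T_S(2t)\le N(t)\le Ce_S(L).                              \label{N}
\ee

Put $\Psi_{S,n}(b)=T_S(bq_n)/e_S(n)$. We claim that for all $b,\eta>0$,
\be
 \Psi_{S,n}(b+\eta)\le\Psi_{S',n}(b)+\eta                 \label{comp}
\ee
if both radii are at most $r$ and $r/n$ is small enough. By eq.(\ref{tail}) we
may restrict to $E_S(\delta n)$ with a small fixed $\delta$. Apply Step 8 with an
error much smaller than $\eta\delta^2$. Let $D^*$ be the distance, outside the hole
of $H$, between its two open crossing clusters, or zero if this is infinite. An
open path between two different clusters of $\Lambda_{Kr}$ meeting $S$ must join
these crossing clusters outside the hole. Hence $|D_S-D^*|\le2Y_S(Kr)$ on
$E_S(\delta n)\cap\cal G$, and by eq.(\ref{Y}) this error is negligible compared
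with $q_n$. On $E_S(Kr)\cap\cal G$, both $D^*$ and the occurrence of
$E_S(\delta n)$ are determined outside the hole, in a way that does not involve
$S$. So eqs.(\ref{mix}) and (\ref{ratio}) give eq.(\ref{comp}).

Next take $S'=\Lambda_{\eps n}$. Let $\cal M$ count the open clusters containing
two sites of $S'$ at chemical distance greater than $bq_n$. By Step 1,
$\E{\cal M}$ converges as $n\to\infty$ for almost all $\eps$ and $b$. Indeed the
conditions defining $\cal M$ are monotone in their thresholds, so generic values
give continuity sets.

Put $R=\eps^{1/10}n$. If ${\cal M}\ge2$, then either $Y_{S'}(R)>bq_n$, or
$A(\eps n,R)$ has four open crossing clusters. Thus
$\P({\cal M}\ge2)=O(\eps^{2.6})$. All moments of $\cal M$ are bounded, so H\"older's
inequality gives $T_{S'}(bq_n)=\E{\cal M}+O(\eps^2)$. The error is negligible
compared with $e_{S'}(n)\asymp\eps^{5/4}$.

Along any sequence with $r/n\to0$, the monotone functions $\Psi_{S,n}$ have
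subsequential limits $\Psi(b)\asymp b^{-\mu}$. By eq.(\ref{comp}) and the last
paragraph, each of them is approximated, as $\eps\to0$, by constant multiples of
the same functions $b\mapsto\lim_n\E{\cal M}$. Any two limits are therefore
proportional. Replacing $n$ by a multiple of $n$ shows that $\Psi(b'b)$ is
proportional to $\Psi(b)$ for every $b'>0$. So $\Psi$ is a power, and
$\Psi(b)=Cb^{-\mu}$. It follows that, for radii $o(L)$,
\be
 {T_S(bt)\over T_S(t)}\to b^{-\mu},\qquad
 {T_S(t)\over e_S(L)}\sim{T_{S'}(t)\over e_{S'}(L)} .      \label{rv}
\ee

Now let $S=\{0,x\}$ and $S'=\{0,(2,0)\}$. Average $\rho(x,\cdot)$ over
$(t,t+\delta t]$ and then let $\delta\to0$. By eqs.(\ref{equi}) and (\ref{rv}),
$\rho(x,t)\sim\mu T_S(t)/t$. By eq.(\ref{ratio}), $e_S(R)/e_{S'}(R)$ has a limit
$a(x)$, with a relative error that vanishes uniformly as $R/|x|\to\infty$. By
eq.(\ref{w}),
\[
 a(x)\asymp\pi_1(|x|)^2/\pi_4(|x|)=|x|^{5/4-5/24+o(1)} .
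\]
This proves (c) with $f(t)=\mu T_{S'}(t)/t$, and eq.(\ref{N}) proves (d).

\step{Step 10. Proof of (a) and (b).}
Let $x/n\to\xi\ne0$. Apply the one-cluster version of Step 8 at both seeds, with
$S=\{0\}$, $S'=\Lambda_{\eps n}$ and $\eps$ small. On the good events, and if the
arms are present, both $D(0,x)$ and the distance from $S'$ to $x+S'$ can be
replaced by the distance, outside the two holes, between the two unique crossing
clusters. The errors are negligible by eq.(\ref{Y}). Hence, by eqs.(\ref{mix}) and
(\ref{ratio}), the two functions of $b$
\[
 {\P(D(0,x)\le bq_n)\over\pi_1(n)^2}\qquad\mbox{and}\qquad
 {\P(D(S',x+S')\le bq_n)\over\pi_1(\eps n,n)^2}
\]
agree for large $n$, up to an additive error and a shift in $b$ which vanish with
$\eps$.

The second numerator differs by $O(\eps)$ from the expected number of clusters
which realize the connection, since two clusters require four arms. This error is
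negligible, as the denominator is at least $c\eps^{1/4}$. The expectation converges
for almost all $\eps,b$ by Step 1, and the denominator converges too. So the first
function converges weakly, to a limit which depends only on $\xi$. By
eq.(\ref{equi}) and the Arzel\`a--Ascoli theorem,
$q_n\rho(x,\lfloor bq_n\rfloor)/\pi_1(n)^2$ then converges uniformly for
$b\in[1/2,2]$. Taking $n=L$ proves the convergence in (a). Since it holds along
every sequence with $x/L\to\xi$, the limit $\phi$ is continuous.

By (c) and eq.(\ref{w}), $\phi(\xi)>0$ for small $\xi$. Apply (c) to the same $x$
at two times, with length scales $L$ and $L/\zeta$, where $0<\zeta\le1$. As a
function of $L$, $tf(t)/\pi_1(L)^2$ varies regularly with index
$-5/4+5/24=-25/24$. Therefore
\[
 \phi(\zeta\xi)=(1+o(1))\,\zeta^{25/24}\phi(\xi)\qquad(\xi\to0),
\]
uniformly in $\zeta\le1$. Along each ray this is the Cauchy criterion for the
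logarithm of $\zeta^{-25/24}\phi(\zeta\xi)$. Part (b) follows, and the proof is
complete.

\medskip
Finally, we note a consequence and some limits of the result. By (c), the moments
of $D(0,x)$, given that it is finite, are finite below order $\mu$ and infinite
above. On the triangular lattice this identifies the tail exponent left open in
\cite{dhs}. We do not compute $\dm$. By (b), the conjecture of \cite{porto} is
equivalent to $\dm=55/48$, as Ziff anticipated. We do not exclude that value
rigorously, though it is far from the numerical estimate $1.13077(2)$
\cite{zhou}. Nor do we treat the isotropy of $\phi$, bond percolation on the square
lattice, or three dimensions.

\begin{thebibliography}{99}
\bibitem{porto} M. Porto, S. Havlin, H.E. Roman and A. Bunde, Phys. Rev. E
 {\bf 58}, R5205 (1998).
\bibitem{grass} P. Grassberger, J. Phys. A {\bf 32}, 6233 (1999).
\bibitem{dok} N.V. Dokholyan {\it et al.}, J. Stat. Phys. {\bf 93}, 603 (1998).
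\bibitem{ziff} R.M. Ziff, J. Phys. A {\bf 32}, L457 (1999).
\bibitem{dhs} M. Damron, J. Hanson and P. Sosoe, {\it On the chemical distance in
 critical percolation II}, arXiv:1601.03464.
\bibitem{dmmy} I. Dankovi\'c, M. Markering, J. Miller and Y. Yuan, {\it The
 scaling limit of random walk and the intrinsic metric on planar critical
 percolation}, arXiv:2604.14122.
\bibitem{kesten} H. Kesten, Commun. Math. Phys. {\bf 109}, 109 (1987).
\bibitem{pattern} H. Kesten, J. Math. Phys. {\bf 4}, 960 (1963).
\bibitem{ag} M. Aizenman and G. Grimmett, J. Stat. Phys. {\bf 63}, 817 (1991).
\bibitem{nolin} P. Nolin, Electron. J. Probab. {\bf 13}, 1562 (2008).
\bibitem{sw} S. Smirnov and W. Werner, Math. Res. Lett. {\bf 8}, 729 (2001).
\bibitem{lsw} G.F. Lawler, O. Schramm and W. Werner, Electron. J. Probab.
 {\bf 7}, no. 2 (2002).
\bibitem{gps} C. Garban, G. Pete and O. Schramm, J. Amer. Math. Soc. {\bf 26}, 939
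 (2013); the ratio limit theorems are in Sec. 4.5.
\bibitem{iic} H. Kesten, Probab. Theory Relat. Fields {\bf 73}, 369 (1986).
\bibitem{bs} D. Basu and A. Sapozhnikov, Electron. Commun. Probab. {\bf 22},
 no. 26 (2017).
\bibitem{birk} G. Birkhoff, Trans. Amer. Math. Soc. {\bf 85}, 219 (1957).
\bibitem{zhou} Z. Zhou, J. Yang, Y. Deng and R.M. Ziff, Phys. Rev. E {\bf 86},
 061101 (2012).
\end{thebibliography}

\end{document}
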